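\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\om}{\Omega}\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}\newcommand{\ud}{\mathrm{d}}
\newcommand{\be}{\begin{equation}}\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\vp}{\varphi}\newcommand{\vt}{\vartheta}

\begin{document}

\title{\textbf{Non-unique extinction profiles for the fast diffusion equation in bounded domains}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a solution of the fast diffusion equation in a bounded smooth domain can have more than one extinction profile. At the Sobolev critical exponent in every dimension $n\ge5$, and for $m$ close to $1$ in every dimension $n\ge3$, we construct a domain and a sign-changing solution whose rescalings run infinitely many times around a closed curve of steady states. The construction also gives a bounded nonconvergent solution of $\pa_tu=\Delta u+|u|^{p-1}u$ in a smooth convex domain.
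\end{abstract}

\section{Introduction}

Let $\om\subset\R^n$, $n\ge3$, be a bounded smooth domain, and let $0<m<1$. Writing $a^{[m]}=|a|^{m-1}a$, we consider the fast diffusion equation
\be\label{eq:fde}
\pa_t\rho=\Delta\rho^{[m]}\ \mbox{ in }\om\times(0,\infty),\qquad \rho=0\ \mbox{ on }\pa\om\times(0,\infty),\qquad \rho|_{t=0}=\rho_0 .
\ee
Set $p=1/m$. We assume that $p\le\frac{n+2}{n-2}$ and $\rho_0^{[m]}\in H_0^1(\om)\setminus\{0\}$, and we allow $\rho_0$ to change sign. The solution vanishes identically from a finite time $T^*$ on, and
\[
\widetilde u(t):=\big((1-m)(T^*-t)\big)^{-\frac m{1-m}}\rho^{[m]}(\cdot,t)
\]
stays bounded in $H^1_0(\om)$. An \emph{extinction profile} of $\rho$ is a limit of $\widetilde u(t_j)$ in $H_0^1(\om)$ along a sequence $t_j\uparrow T^*$. Profiles are nonzero solutions of
\be\label{eq:elliptic}
-\Delta S=S^{[p]}\quad\mbox{in }\om,\qquad S=0\quad\mbox{on }\pa\om .
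\ee
This paper concerns the question of whether the profile can depend on the sequence.

In the subcritical range, the existence of profiles goes back to Berryman-Holland \cite{BH}; for signed solutions see Savar\'e-Vespri \cite{SV} and Akagi-Kajikiya \cite{AK}. Feireisl-Simondon \cite{FS} proved that a nonnegative solution has only one profile. Convergence in relative error and its rates were then studied by Bonforte-Grillo-V\'azquez \cite{BGV}, Bonforte-Figalli \cite{BF}, Akagi \cite{A23}, Jin-Xiong \cite{JX23} and Choi-McCann-Seis \cite{CMS}.

At the critical exponent $m=\frac{n-2}{n+2}$ a solution may concentrate instead; see Galaktionov-King \cite{GK} and Sire-Wei-Zheng \cite{SWZ}. Jin-Xiong \cite{JX24} showed that, up to the energy of two bubbles, a nonnegative solution either converges to a steady state or forms a single bubble. They also showed, at any energy, that a nonnegative solution which has a profile converges to it.

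These uniqueness theorems rest on the {\L}ojasiewicz-Simon inequality \cite{Simon}, and thus on the analyticity of the energy near a positive steady state. Near a sign-changing one, the energy is analytic only if $p$ is an odd integer. For other exponents, uniqueness is known when the profiles are isolated, but to our knowledge the general case has remained open. One could suspect that the obstacle is only technical, since $|u|^{p+1}$ is analytic except at $u=0$. Our main theorem shows that it is not.

\begin{thm}\label{thm:main}
Suppose that one of the following holds:
\begin{itemize}
\item[(i).] $n\ge5$ and $m=\frac{n-2}{n+2}$;
\item[(ii).] $n\ge3$ and $m_0<m<1$, where $m_0<1$ depends only on $n$.
\end{itemize}
Then there exist a bounded domain $\om\subset\R^n$ with $C^\infty$ boundary, a simple closed $C^1$ curve $\Gamma\subset H_0^1(\om)$ of sign-changing solutions of \eqref{eq:elliptic}, and a solution of \eqref{eq:fde} with $\rho_0^{[m]}\in C_c^\infty(\om)$, such that
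\[
\lim_{t\to(T^*)^-}\operatorname{dist}_{H^1_0(\om)}(\widetilde u(t),\Gamma)=0
\]
and every element of $\Gamma$ is an extinction profile of $\rho$.

In case (ii), $\om=-\om$ can be taken convex and arbitrarily $C^2$ close to a ball, and the conclusion holds for a nonempty open set of odd data $\rho_0^{[m]}\in H_0^1(\om)$.
\end{thm}

Part (i) covers every dimension in which the critical exponent is not an odd integer. For $n=3,4$ the energy is a polynomial and the mechanism below is absent. We do not reach all subcritical exponents. The proof of (ii) applies to any subcritical $p$ that is not an odd integer and for which the dipole solution in the ball is nondegenerate, in the sense of condition (H) below. We verify this only for $p$ near $1$.

The same domains give a counterexample for the semilinear heat equation.

\begin{thm}\label{thm:heat}
Let $n\ge3$ and $1<p<1/m_0$. There exist a smooth bounded convex domain $\om\subset\R^n$ and a bounded global solution of
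\[
\pa_tu=\Delta u+|u|^{p-1}u\quad\mbox{in }\om\times(0,\infty),\qquad u=0\quad\mbox{on }\pa\om\times(0,\infty),
\]
whose $\omega$-limit set is a simple closed curve of steady states.
\end{thm}

Pol\'a\v cik-Rybakowski \cite{PR} and Pol\'a\v cik-Simondon \cite{PS} found nonconvergent bounded solutions of $\pa_tu=\Delta u+f(x,u)$ by designing $f$, including its dependence on $x$. We know of no earlier example with $f$ independent of $x$. In Theorems \ref{thm:main} and \ref{thm:heat} the equation is fixed, and only the domain is at our disposal.

We start from a ball, where the rotations of a dipole solution form a sphere $\{U_\xi\}$ of steady states. (In case (i) it is a ball of the hyperbolic space $\mathbb H^3$, to which the problem reduces by conformal invariance.) Moving the boundary by a function $v$ produces a reduced energy $f_v(\xi)$ on this sphere. For positive solutions, such a function is analytic even if the boundary is not. Here the nodal set meets the boundary, and the boundary flux has a singularity of finite order along the intersection, which moves with $\xi$. As a result, the derivative of $v\mapsto f_v$ is a transform of Funk type that can be inverted with a finite loss of derivatives. A Nash-Moser iteration then shows that \emph{every} small smooth even function is the reduced energy of some domain, near a given great circle (Theorem \ref{thm:prescribe}). Guillemin \cite{Gu} and Ambrozio-Marques-Neves \cite{AMN} used the Funk transform in a similar way to construct Zoll metrics.

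We prescribe a valley that spirals towards the great circle, as in the finite dimensional example of Palis-de Melo \cite{PdM}. Equation \eqref{eq:fde} is singular on the moving nodal set, so we avoid center manifolds and keep the solution in the valley by the dissipation of energy alone.

The paper is organized as follows. Section \ref{sec:pre} constructs the dipoles and defines the reduced energy. Section \ref{sec:nodal} studies the nodal set at the boundary. In Section \ref{sec:prescribe} we prescribe the reduced energy. In Section \ref{sec:dynamics} we analyze the dynamics and prove the two theorems.

\section{Preliminaries}\label{sec:pre}

Throughout, $d\ge3$, $B$ is the unit ball of $\R^d$, $\Sp=\pa B$ and $B^+=B\cap\{x_1>0\}$. The exponent $1<p<\frac{d+2}{d-2}$ is not an odd integer. The functions $V\ge0$ and $W>0$ are radial and smooth near $\overline B$, and $\cL=-\Delta+V$. Unless a variable is specified, \emph{odd} and \emph{even} refer to $x\mapsto-x$. We use the coordinates
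\[
x=(1-y)(\sin\vt,\,z\cos\vt),\qquad |\vt|\le\pi/2,\quad z\in\Sp^{d-2},
\]
and call $\{y=\vt=0\}$ the equator. The energy is
\[
E(u)=\int\Big(\frac12|\nabla u|^2+\frac12Vu^2-\frac1{p+1}W|u|^{p+1}\Big)\,\ud x .
\]

\subsection{Nondegenerate dipoles}

We need the following condition.
\begin{itemize}
\item[(H)] There is a solution $U\in H_0^1(B)$ of $\cL U=WU^{[p]}$ that is symmetric about the $x_1$-axis, odd in $x_1$, and positive in $B^+$. On the odd functions of $H_0^1(B)$, the operator $L=\cL-pW|U|^{p-1}$ has exactly one negative eigenvalue, and its kernel is spanned by $Z_j=x_j\pa_1U-x_1\pa_jU$, $2\le j\le d$.
\end{itemize}
The $Z_j$ always belong to the kernel. They are independent, since
\be\label{eq:Z}
\int_BZ_jx_i=\delta_{ij}\int_Bx_1U,\qquad 2\le i,j\le d.
\ee

\begin{lem}\label{lem:near1}
There is $p_0(d)\in(1,1+\frac4d)$ such that (H) holds for $V=0$, $W=1$ and $1<p<p_0$.
\end{lem}

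\begin{proof}
Minimize $\|\nabla u\|_2^2$ among the axially symmetric functions that are odd in $x_1$ and have $\|u\|_{p+1}=1$. There is a minimizer $u_p$ that is positive in $B^+$, and $-\Delta u_p=\lambda_pu_p^{[p]}$. Let $\lambda$ be the first Dirichlet eigenvalue on odd functions. It has multiplicity $d$. Testing with an eigenfunction gives $\limsup_{p\to1}\lambda_p\le\lambda$, and then the $u_p$ are uniformly bounded by elliptic estimates. Hence $U=\lambda_p^{1/(p-1)}u_p$ satisfies $p|U|^{p-1}\le\lambda+o(1)$. For $p$ near $1$, $L$ therefore has at most $d$ nonpositive eigenvalues on odd functions. The $Z_j$ account for $d-1$ of them, and $\int ULU<0$ accounts for the last.
\end{proof}

Now let $n\ge5$ and $p=\frac{n+2}{n-2}$, so that $1<p<3$. Write points of $\R^n$ as $(x',x'')\in\R^2\times\R^{n-2}$. The half space $\{(x',|x''|)\}$ is a model of $\mathbb H^3$, and the flat metric equals $|x''|^2(g_{\mathbb H^3}+g_{\Sp^{n-3}})$. For a function $u$ of $(x',|x''|)$, conformal covariance gives
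\[
-\Delta u=|x''|^{-\frac{n+2}2}\Big(-\Delta_{\mathbb H^3}+\frac{(n-2)(n-6)}4\Big)\big(|x''|^{\frac{n-2}2}u\big).
\]
Pass to the Poincar\'e ball, with $\{x'=0\}$ as the $x_1$-axis, and dilate the ball of Euclidean radius $r<1$ onto $B\subset\R^3$. Put $w=\big(\frac2{1-r^2|x|^2}\big)^{1/2}|x''|^{\frac{n-2}2}u$. Then $\pa_tu^{[p]}=\Delta u$ becomes $W\pa_tw^{[p]}=-\cL w$, where
\be\label{eq:VW}
d=3,\qquad V=\frac{(n-3)(n-5)r^2}{(1-r^2|x|^2)^2},\qquad W=r^2\Big(\frac2{1-r^2|x|^2}\Big)^{\frac{5-p}2}.
\ee
The integrals $\int|\nabla u|^2$ and $\int|u|^{p+1}$ become the same constant multiple of $\int w\cL w$ and $\int W|w|^{p+1}$. We call $u$ the \emph{lift} of $w$. A smooth domain close to $B$ lifts to a smooth bounded domain of $\R^n$.

\begin{lem}\label{lem:hyp}
For every $n\ge5$ there is $r\in(0,1)$ such that (H) holds for \eqref{eq:VW}.
\end{lem}

\begin{proof}
\textit{Step 1.} Let $E_r$ be the energy for \eqref{eq:VW}, and let $\mathcal E(r,u)=\max_{t>0}E_r(tu)$. Its minimum $e(r)$ over $H_0^1(B^+)\setminus\{0\}$ is attained and is continuous in $r$. By spherical cap symmetrization, there is a positive minimizer $U$ that is axially symmetric with $\pa_\vt U\ge0$. We normalize it to solve the equation, and extend it oddly.

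Expand functions on $B$ in Fourier modes of order $l$ about the axis. Since $Z_j=z_j\pa_\vt U$ and $\pa_\vt U\ge0$, these are the ground states for $|l|=1$. So $L\ge0$ on those modes, with kernel spanned by $Z_2,Z_3$, and $L>0$ for $|l|\ge2$. An odd function with $l=0$ vanishes on $\{x_1=0\}$, and on such functions $L$ has one negative eigenvalue by minimality. It remains to exclude an axially symmetric $\phi\in H_0^1(B^+)\setminus\{0\}$ with $L\phi=0$. Such a $\phi$ is a second eigenfunction, so it has exactly two nodal domains.

\textit{Step 2.} If $r$ is close to $1$, then $\phi$ changes sign on the axis.

Indeed, as $r\to1$ the half balls contain arbitrarily large geodesic balls, and $\{x''=0\}$ has zero capacity. So the lifts of $U|_{B^+}$ form a minimizing sequence for the Sobolev inequality in $\R^n$. They are invariant under $O(2)\times O(n-2)$. By Lions \cite{Lions}, after dilations they converge in $\dot H^1(\R^n)$ to the standard bubble centered at $0$. Dilations are isometries of $\mathbb H^3$ along the axis. The translated half balls are convex and the bubble is positive, so they exhaust $\mathbb H^3$.

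Normalize the lifts of $\phi$ in $\dot H^1$. The potentials converge in $L^{n/2}$, so a subsequence converges weakly to a nonzero invariant solution of the equation linearized at the bubble. The convergence is locally uniform in $\mathbb H^3$ by elliptic estimates. By \cite{Rey}, the limit is a multiple of the derivative of the bubble with respect to its scale, and this function changes sign on $\{x'=0\}$.

\textit{Step 3.} The points at which $e$ is touched from below by a parabola $P$ are dense. Fix such an $r$ close to $1$. The function $\mathcal E(r',U+t\phi)-P(r')$ has a minimum at $(r',t)=(r,0)$, and its second derivative in $t$ vanishes there. Hence so does its mixed derivative, which equals $\pa_rE_r'(U)\phi$ because $E_r''(U)[U,\phi]=0$. Since $U(r'x/r)$ solves the equation with parameter $r'$, we have $\pa_rE'_r(U)=-r^{-1}L(x\cdot\nabla U)$. Green's formula gives the first of the identities
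\be\label{eq:two}
\int_{\Sp\cap\pa B^+}\pa_\nu U\,\pa_\nu\phi=0,\qquad \int_{\pa B^+}(J\cdot\nu)\,\pa_\nu U\,\pa_\nu\phi=0 .
\ee
Here $J=(1+r^2|x|^2)e_1-2r^2x_1x$ generates the hyperbolic translations along the axis. The second identity holds because these translations give a solution of the linearized equation with boundary values $(J\cdot\nu)\pa_\nu U$.

We finish with a nodal line argument in the spirit of Lin \cite{Lin}. The meridian section of $B^+$ is a quarter disc. Follow its boundary from the pole along the arc, and then along the flat side to the center. The function $\pa_\nu\phi$ cannot take three alternating signs on this path. Otherwise we could join the first and third points within one nodal domain, and the second point to the axis within the other, and these two curves would cross.

Now $\pa_\nu U<0$ off the equator, and $\pa_\nu\phi\not\equiv0$ on the arc by unique continuation. By the first identity in \eqref{eq:two}, $\pa_\nu\phi$ changes sign at a point of the arc, say with $x_1=c$, and keeps a weak sign on each side of that point. But $J\cdot\nu=(1-r^2)x_1$ on the arc, and $J\cdot\nu<0$ on the flat side. So $J\cdot\nu-(1-r^2)c\,\mathbf 1_{\Sp}$ changes sign exactly at the same point. This contradicts \eqref{eq:two}.
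\end{proof}

From now on we assume (H).

\subsection{The reduced energy}

Fix a smooth function $0\le\chi_0\le1$ that vanishes near $0$ and equals $1$ on $[\frac12,\infty)$. For a small even $v\in C^\infty(\Sp)$, let
\[
F_v(x)=\big(1+\chi_0(|x|)v(x/|x|)\big)x,\qquad D_v=F_v(B).
\]
Let $H$ be the space of odd functions in $H_0^1(D_v)$, with norm $\|\cdot\|$. For $\xi\in\Sp$, let $U_\xi$ be the rotation of $U$ with axis $\xi$, and let
\[
H_\xi=\Big\{u\in H:\ \int u\,x\,\ud x\in\R\xi\Big\}.
\]
When $v=0$, (H) and \eqref{eq:Z} show that $E''(U_\xi)$ is nondegenerate of index one on $H_\xi$. By the implicit function theorem, if $\|v\|_{C^2}$ is small then $E|_{H_\xi}$ has a unique critical point $u_\xi$ near $U_\xi\circ F_v^{-1}$. The map $\xi\mapsto u_\xi\circ F_v$ is $C^1$ close to $\xi\mapsto U_\xi$, and $u_{-\xi}=-u_\xi$. The \emph{reduced energy} is the even function
\[
f_v(\xi)=E(u_\xi),\qquad\mbox{so that } f_0\equiv E(U).
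\]
There is a multiplier $\mu\perp\xi$ such that
\be\label{eq:mu}
\cL u_\xi=Wu_\xi^{[p]}+\mu\cdot x,\qquad \nabla f_v(\xi)=\Big(\int u_\xi\,x\cdot\xi\Big)\mu .
\ee
The second formula follows by differentiating $f_v$ and the constraint. Thus $u_\xi$ is a steady state whenever $\nabla f_v(\xi)=0$.

\begin{lem}\label{lem:local}
There are $\delta_0,c,C>0$ such that, if $u\in H_\xi$ and $\|u-u_\xi\|\le\delta_0$, then
\[
\|u-u_\xi\|+|\nabla f_v(\xi)|+|E(u)-f_v(\xi)|^{1/2}\le C\|E'(u)\|_{H^{-1}} .
\]
If also $E'(u)u=0$, then $E(u)\ge f_v(\xi)+c\|u-u_\xi\|^2$.
\end{lem}

\begin{proof}
On $H_\xi$, $E'(u_\xi)$ vanishes and $E''(u_\xi)$ is nondegenerate. Since $E$ is $C^2$, we get $\|u-u_\xi\|\le C\|E'(u)\|$ and $|E(u)-f_v(\xi)|\le C\|u-u_\xi\|^2$. By \eqref{eq:mu}, $|\nabla f_v(\xi)|\le C\|E'(u_\xi)\|\le C\|E'(u)\|+C\|u-u_\xi\|$. Finally, $E''(u_\xi)$ has index one on $H_\xi$, and $u_\xi$ is a negative direction. So it is positive definite on the $E''(u_\xi)$-orthogonal complement of $u_\xi$, which is the tangent space of $\{E'(u)u=0\}$.
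\end{proof}

\subsection{Tame quantities}\label{sec:tame}

Let $N\ge1$ and $k\ge1$. A smooth map $F$ between subsets of Banach spaces belongs to $\cT_k$ if
\[
\|D^jF\|\le C_jN^{(j-k)_+}\qquad\mbox{for all }j\ge0 .
\]
By the Leibniz and Fa\`a di Bruno formulas, $\cT_k$ is stable under products and compositions. It is also stable under inverses and implicit functions, as long as the linear inverse involved is bounded. The new constants depend on the old ones, but not on $N$. Differentiation maps $\cT_k$ to $\cT_{k-1}$.

A family $v_\tau$ of even functions, with $\tau$ a finite dimensional parameter, is \emph{admissible} if $\|v_\tau\|_{C^k}\le\va_0$ and $(x,\tau)\mapsto v_\tau(x)$ belongs to $\cT_k$. A quantity built from $v_\tau$ is \emph{tame} if it belongs to $\cT_{k-\ell}$ and its $j$-th constant depends only on the constants $C_0,\dots,C_{j+\ell}$ of $v_\tau$. Here the loss $\ell$ depends only on $d$ and $p$, and may increase from line to line. Only finitely many losses occur. We fix $k$ much larger than all of them, and then $\va_0$ small.

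The derivatives of order at most $k-\ell$ of a tame quantity are controlled by $C_0,\dots,C_k$ alone. Applying this to the families $v+\tau w/\|w\|_{C^k}$, we see that tame quantities and their low order derivatives have uniformly bounded first and second derivatives with respect to $v\in C^k$. In particular, they are within $C\va_0$ of their values at $v=0$.

\section{The nodal set at the boundary}\label{sec:nodal}

Let $v_\tau$ be admissible. Locally on $\Sp$, choose rotations $R_\xi$ depending smoothly on $\xi$, with $R_\xi e_1=\xi$. We pull $u_\xi$ back by $F_{v_\tau}\circ R_\xi$, and regard $\xi$ as part of $\tau$. Then $u$ solves
\be\label{eq:pull}
\mathcal Au:=-\pa_i(a^{ij}\pa_ju)+a^0u=\varrho\,u^{[p]}+\sum_{j=2}^d\mu_jY_j\ \mbox{ in }B,\qquad u|_{\Sp}=0,\qquad \int_BuY_j=0 .
\ee
The coefficients $(a^{ij},a^0,\varrho,Y_j)$ are tame and $C^4$ close to $(\delta^{ij},V,W,x_j)$. The $Y_j$ are odd, and the others are even. Any system with these properties has exactly one odd solution near $U$ in $H_0^1(B)$.

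Put $b=1-|x|^2$, $q=u/b$, $Q=U/b$ and $\alpha=\min(p-1,\frac12)$. By Schauder theory, $U\in C^{3,\alpha}(\overline B)$. Regard $U/x_1$ as a function on the unit ball of $\R^{d+2}$ that is radial in the first three variables. It is a nonnegative supersolution of $-\Delta+V$. So the maximum principle and the Hopf lemma show that $Q/x_1\in C^1(\overline B)$ is positive on $\overline B$.

\subsection{Straightening the nodal set}

Although $u^{[p]}$ is not a smooth function of $u$, it becomes one after a partial hodograph transform (cf. \cite{KN}). We call a function $G(t,y,z,\tau)$ \emph{conormal} if it is tame in $(\log|t|,z,\tau)$, uniformly in $y$ and in the sign of $t$.

\begin{lem}\label{lem:hodo}
The functions $f_{v_\tau}(\xi)$ and $\mu$ are tame. For any fixed $\delta>0$, the restriction of $q$ to $\Sp\cap\{|x_1|\ge\delta\}$ is tame if $\va_0$ is small. In a fixed neighborhood of the equator,
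\be\label{eq:structure}
q=t\,G(t,y,z),\qquad t=\vt-h(z)-y\,G_1(y,z),
\ee
where $h$ is tame, $G$ and $G_1$ are conormal, and $G\ge c>0$.
\end{lem}

\begin{proof}
Let $\mathcal X$ be the Banach space of odd $\zeta\in C^{1,\alpha}(\overline B)$ with $b\nabla^2\zeta\in C^\alpha(\overline B)$. Multiplication by $b$ maps $\mathcal X$ isomorphically onto the odd functions in $C^{2,\alpha}(\overline B)$ that vanish on $\Sp$. The vector field
\[
X=(|x|^2+1-\chi_0(|x|))e_1-x_1x
\]
is even and tangent to $\Sp$. It is a positive multiple of $e_1$ on $\{x_1=0\}$, and of $\pa_\vt$ near the equator. Take $\delta$ so small that $XQ>0$ for $|x_1|\le\delta$. Let $0\le\chi(x_1)\le1$ be an even cutoff function supported there and equal to $1$ for $|x_1|\le\delta/2$.

For small $\zeta\in\mathcal X$, let $\Phi_\zeta(x)$ be the point reached from $x$ by following $X$ for the time $-\chi\zeta(x)$. Then $\Phi_\zeta$ is an odd diffeomorphism of $\overline B$, and $b\circ\Phi_\zeta$ equals $b$ times a smooth positive function of $(x,\zeta)$. We look for $q$ in the form
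\be\label{eq:ansatz}
q\circ\Phi_\zeta=Q+(1-\chi)\zeta .
\ee
Compose the equation in \eqref{eq:pull} with $\Phi_\zeta$. In $\mathcal A(bq)$, the second derivatives of $q$ carry a factor $b$. So $\mathcal A(bq)\circ\Phi_\zeta$ is a smooth function of $x$, of $(\zeta,\nabla\zeta,b\nabla^2\zeta)$, of $(Q,\nabla Q,b\nabla^2Q)$, and of the coefficients and their gradients composed with $\Phi_\zeta$. Moreover,
\[
q^{[p]}\circ\Phi_\zeta=Q^{[p]}\big(1+(1-\chi)\zeta/Q\big)^p,
\]
which is smooth in $\zeta$ because $1-\chi$ vanishes near the zeros of $Q$. After changing variables in the constraints, \eqref{eq:pull} thus reads $\mathcal F(\tau,\zeta,\mu)=0$, where $\mathcal F$ is tame with values in $C^\alpha_{\rm odd}(\overline B)\times\R^{d-1}$.

For the unperturbed coefficients we have $\mathcal F(0,0)=0$, and the derivative there is
\[
(\zeta,\mu)\mapsto\Big(L\phi-\sum_j\mu_jx_j,\ \Big(\int_B\phi\,x_j\Big)_j\Big),\qquad \phi=b\,(\chi XQ+1-\chi)\zeta .
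\]
The factor $\chi XQ+1-\chi$ is positive, and it multiplies $\mathcal X$ into itself because $U\in C^{3,\alpha}$. By (H) and \eqref{eq:Z}, the derivative is an isomorphism. The implicit function theorem gives a tame solution $(\zeta,\mu)\in\mathcal X\times\R^{d-1}$, and by uniqueness it represents $u$. The energy is tame by the same change of variables.

To obtain regularity in $x$, we add two parameters. Rotating the coefficients by $R$ near the identity replaces $u$ by $u\circ R$. Multiplying $\varrho$ by $\lambda^{p-1}$, with $\lambda$ near $1$, replaces $u$ by $u/\lambda$. Both claims follow from uniqueness, and $\zeta$ is tame in $(\tau,R,\lambda)$. Where $|x_1|>\delta$ we have $q=Q+\zeta$. So $q(Rx)$ is tame in $(\tau,R)$ there, which proves the second assertion.

Near the equator, solve $q(\vt,y,z)=t$ for $\vt=\Theta(t,y,z)$. By \eqref{eq:ansatz}, this parametrization is $\Phi_\zeta$ composed with the corresponding one for $Q$. So $\Theta$ is a tame function of the parameters with values in $C^1$, and $\pa_t\Theta\ge c$. The parameters $\lambda$ and $R\in SO(d-1)$ replace $\Theta$ by $\Theta(\lambda t,y,Rz)$. Hence $h(z):=\Theta(0,0,z)$ is tame, and $\pa_t\Theta$ and $\pa_y\Theta$ are conormal. Therefore
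\[
\Theta(0,y,z)=h(z)+yG_1(y,z),\qquad \Theta(t,y,z)-\Theta(0,y,z)=tG_0(t,y,z),
\]
with $G_1$ and $G_0\ge c$ conormal. Inverting $t\mapsto tG_0$ in the variable $\log|t|$ gives \eqref{eq:structure}.
\end{proof}

\subsection{The singularity of the boundary flux}

The function $E(u)-\mu\cdot\int ux$ is stationary at $u_\xi$, and $u_\xi$ vanishes on $\pa D_v$. So Hadamard's formula gives the derivative of $f_v$ with respect to $v$:
\be\label{eq:hadamard}
\begin{split}
\mathcal R_vw(\xi)&:=\frac{\ud}{\ud\tau}\Big|_{\tau=0}f_{v+\tau w}(\xi)=-\int_{\Sp}K(x,\xi)w(x)\,\ud x,\\
K(x,\xi)&=\tfrac12(1+v(x))^{d-1}|\nabla u_\xi(F_v(x))|^2 .
\end{split}
\ee
In the pulled back variables, $K=(\beta q)^2$ with $\beta$ positive and tame. Put $\vp=\vt-h(z)$, so that $K$ vanishes on $\{\vp=0\}$. Fix a cutoff function $\chi_1(\vp)$ with small support that equals $1$ near $0$, and let
\[
a(s,z)=\int e^{-is\vp}\chi_1\beta q\,\ud\vp,\qquad \widehat K(s,z)=\int e^{-is\vp}\chi_1^2K\,\ud\vp\qquad\mbox{at }y=0 .
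\]
A function of $(s,z,\tau)$ is a \emph{tame symbol of order $\gamma$} if it is tame for $|s|\le2$, and its product with $|s|^{-\gamma}$ is tame in $(\log|s|,z,\tau)$ for $|s|\ge1$.

\begin{prop}\label{prop:symbol}
$\widehat K$ is a tame symbol of order $-2p-3$. If $v=0$, then $|s|^{2p+3}\widehat K$ has the same nonzero limit as $s\to\pm\infty$.
\end{prop}

\begin{proof}
\textit{Step 1.} We show that $a$ is a tame symbol of order $-2p-2$. The range $|s|\le2$ is covered by \eqref{eq:structure}. Since $q$ is real, it remains to consider $s\ge1$.

We use the standard parametrix of the Dirichlet problem in the coordinates $(\vp,y,z)$. Let $\kappa(\vp,z)$ be the root with positive real part of $a^{yy}\kappa^2+2ia^{y\vp}\kappa-a^{\vp\vp}=0$ at $y=0$. Given $\omega\in C^\infty(\Sp^{d-2})$, consider finite sums
\be\label{eq:wkb}
e^{-is\vp-sy\kappa}\sum_IP_I(sy,s^{-1})\,\pa_z^I\omega(z).
\ee
Here the $\pa_z^I$ are products of rotation fields, and the $P_I$ are polynomials whose coefficients are tame functions of $(\vp,y,z,\tau)$, supported near the equator. To leading order in $s$ at fixed $sy$, the operator $\mathcal A$ acts on a polynomial $P(sy)$ as $s^2(c_1P''+c_2P')$, with $c_1,c_2$ bounded away from zero. This map sends the polynomials vanishing at $0$ onto all polynomials.

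Fix an integer $M>2p+3$. After $M+1$ corrections we obtain a function $\Psi$ of the form \eqref{eq:wkb} such that $s^M\mathcal A\Psi$ also has this form. Its boundary value can be any prescribed tame multiple of $e^{-is\vp}\chi_1\omega$. Since $\pa_\nu u=-2q$ on $\Sp$, for a suitable positive multiple Green's formula reads
\be\label{eq:green}
\int a(s,z)\omega(z)\,\ud z=\int_B\varrho\,u^{[p]}\Psi-\int_Bu\,\mathcal A\Psi+\sum_j\mu_j\int_BY_j\Psi .
\ee
In the last term, we move the derivatives off $\omega$ and integrate by parts $M$ times in $\vp$. It contributes to $a$ a tame symbol of order $-M$.

In the other two terms we use the coordinates $(t,y,z)$ of \eqref{eq:structure}, in which $\vp=t+yG_1$. The exponential in \eqref{eq:wkb} becomes $e^{-ist}e^{-syG_2}$, with $G_2$ conormal and $\operatorname{Re}G_2\ge c$. Again we move the derivatives off $\omega$. Since $\omega$ is arbitrary, these terms contribute to $a(s,z)$ a finite sum of integrals
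\be\label{eq:osc}
s^{-j}\int_0^\infty\!\!\int_\R t^{[\sigma]}y^\sigma(sy)^l\,G_3\,e^{-syG_2}e^{-ist}\,\ud t\,\ud y,
\ee
where $G_3$ is conormal with bounded support, $l\ge0$, and either $\sigma=p$, $j\ge0$ or $\sigma=1$, $j\ge M$.

The $r$-th derivative in $t$ of the factor multiplying $e^{-ist}$ is $O(|t|^{\sigma-r}y^\sigma e^{-csy})$. Split the integral smoothly at $|t|\sim1/s$, and integrate by parts $\lfloor\sigma\rfloor+2$ times in the outer part. This bounds \eqref{eq:osc} by $Cs^{-j-2\sigma-2}$. Derivatives in $z$ and $\tau$ preserve the form of \eqref{eq:osc}. So does $s\pa_s$, which acts on $e^{-ist}$ as $t\pa_t$ and can be integrated by parts. Each such operation puts at most one more derivative on $G_2$ or $G_3$. Thus \eqref{eq:osc} is a tame symbol of order $-j-2\sigma-2$, and Step 1 follows.

\textit{Step 2.} Let $v=0$. Then $t=\vp=\vt$ and $\kappa=1$, and
\[
a(s)=\int_0^\infty\!\!\int_\R t^{[p]}y^p\,G_3(t,y)\,e^{-ist-sy}\,\ud t\,\ud y+O(s^{-2p-3}),
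\]
where $G_3$ is conormal and $C^1$, with $G_3(0,0)>0$. The difference $G_3-G_3(0,0)$ is $O(|t|+y)$. By interpolation, its derivatives in $\log|t|$ are $O(|t|^{1/2}+y^{1/2})$. By the estimate of Step 1, replacing $G_3$ near the origin by $G_3(0,0)$ makes an error $O(s^{-2p-5/2})$. Hence
\be\label{eq:leading}
\lim_{s\to\infty}s^{2p+2}a(s)=-2i\,G_3(0,0)\,\Gamma(p+1)^2\cos\frac{\pi p}2 .
\ee
This is nonzero because $p$ is not an odd integer. By Step 1 and interpolation, \eqref{eq:leading} can be differentiated in $s$. Also $a(-s)=-a(s)$.

\textit{Step 3.} Take a smooth function $\psi$ with $\psi(r)+\psi(1-r)=1$ and $\psi(r)=1$ for $r\le\frac13$. Then
\[
\widehat K(s)=\frac1{2\pi}(a*a)(s)=\frac1\pi\int\psi(r/s)\,a(s-r)\,a(r)\,\ud r .
\]
For $|s|\ge1$ and all $r$ we have $\psi(r/s)a(s-r)=a(s)-r\pa_sa(s)+O(r^2|s|^{-2p-4})$, and the remainder has tame bounds in $(\log|s|,z,\tau)$. The function $r^2a(r)$ is integrable, and $\int a\,\ud r=0$ because $q=0$ at $\vp=0$. Therefore
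\[
\widehat K=2i\,\pa_\vp(\beta q)\big|_{\vp=0}\,\pa_sa+\mbox{a tame symbol of order }-2p-4 .
\]
Since $\pa_\vp(\beta q)>0$ at $\vp=0$, the proposition follows from Steps 1 and 2.
\end{proof}

\section{Prescribing the reduced energy}\label{sec:prescribe}

All functions on $\Sp$ in this section are even. Let
\[
\cC=\{\xi\in\Sp:\ \xi_1^2+\xi_2^2=1\},\qquad \cB=\{\xi\in\Sp:\ \xi_1^2+\xi_2^2>1/2\}.
\]

\begin{thm}\label{thm:prescribe}
Assume (H), and let $g\in C^\infty(\Sp)$ be even. For every sufficiently small $\va>0$ there is an even $v\in C^\infty(\Sp)$ such that
\[
f_v=E(U)+\va g\qquad\mbox{on }\cB .
\]
Moreover, $\|v\|_{C^k}\to0$ as $\va\to0$.
\end{thm}

\subsection{Inverting the linearized operator}

Undoing the rotation $R_\xi$, we regard $\vp$ as a tame function $\vp(x,\xi)$, defined where $|x\cdot\xi|$ is small. It is $C^2$ close to $\arcsin(x\cdot\xi)$, and it is odd in $x$ and in $\xi$ separately. Let $\Sigma_\xi=\{x:\vp(x,\xi)=0\}$. Following the classical treatment of generalized Radon transforms (see \cite{Gu,AMN}), we set
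\[
A_v\phi(x)=\int_{\Sp}\delta(\vp(x,\xi'))\,\phi(\xi')\,\ud\xi',\qquad T_v=\mathcal R_vA_v,\qquad\gamma=2p+d+1 .
\]
Thus $A_v\phi(x)$ is an integral of $\phi$, with a tame density, over a hypersurface that is a tame graph over $x^\perp\cap\Sp$.

\begin{lem}\label{lem:psido}
For an admissible family, $T_{v_\tau}$ is a tame function of $\tau$ with values in the bounded operators from $L^2(\Sp)$ to $H^\gamma(\Sp)$. The operator $T_0$ is Fredholm.
\end{lem}

\begin{proof}
The kernel of $-T_v$ is
\[
T(\xi,\xi')=\int_{\Sp}K(x,\xi)\,\delta(\vp(x,\xi'))\,\ud x .
\]
It is even in $\xi'$. If $\xi'$ stays a fixed distance away from $\pm\xi$, then $\Sigma_{\xi'}$ meets $\Sigma_\xi$ transversally. Near the intersection we take $\vp(\cdot,\xi)$ as one of the coordinates on $\Sigma_{\xi'}$. By Lemma \ref{lem:hodo}, $K$ is tame in $(z,\xi,\tau)$ at fixed $\vp$, and it is tame in all variables away from $\Sigma_\xi$. So $T$ is tame in this region.

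Now let $\xi$ and $\xi'$ lie in a small, nearly isometric chart. Parametrize $x\in\Sigma_{\xi'}$ by $z\in\Sp^{d-2}$. As $\vp(x,\xi')=0$, we can write
\[
\vp(x,\xi)=(\xi-\xi')\cdot\Xi(z,\xi,\xi'),
\]
where $\Xi$ is tame and $C^1$ close to $z$. By Fourier inversion,
\[
T(\xi,\xi')=\int_{\Sp^{d-2}}\int_\R e^{is(\xi-\xi')\cdot\Xi}\,a_1(s,z,\xi,\xi')\,\ud s\,\ud z,
\]
where $a_1$ is $\widehat K$, evaluated at the point $x$, times a positive tame density. Bounded values of $s$ give a tame kernel. On each of the sets $s>0$ and $s<0$, the map $(s,z)\mapsto\eta=s\,\Xi$ is a diffeomorphism onto $\R^{d-1}\setminus\{0\}$, and its Jacobian is homogeneous of degree $d-2$ in $s$. Up to a tame kernel, we obtain
\[
T(\xi,\xi')=\int_{\R^{d-1}}e^{i(\xi-\xi')\cdot\eta}\,a_2(\xi,\xi',\eta)\,\ud\eta .
\]
By Proposition \ref{prop:symbol}, $a_2$ is an amplitude of order $-2p-3-(d-2)=-\gamma$ with tame bounds.

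So $T_v$ is a pseudodifferential operator of order $-\gamma$ on $\Sp/\{\pm1\}$. The norm of such an operator from $L^2$ to $H^\gamma$ is bounded by a fixed finite number of seminorms of its amplitude \cite[Section 18.1]{Ho}. Applying this to the $\tau$-derivatives proves the first assertion. When $v=0$, the two signs of $s$ give equal leading terms, and $|a_2(\xi,\xi,\eta)|\ge c|\eta|^{-\gamma}$ for large $\eta$. Hence $T_0$ is elliptic, and therefore Fredholm.
\end{proof}

Since $T_0$ commutes with rotations, it is a scalar on each space of even spherical harmonics. Its kernel and cokernel are thus the same finite sum $\mathcal K$ of these spaces. Let $\Pi$ be the orthogonal projection onto $\mathcal K$. Fix a smooth even function $\chi_2\ge0$, not identically zero, that vanishes on $\cB$. The elements of $\mathcal K$ are polynomials, so $\Pi\chi_2\Pi$ is positive definite on $\mathcal K$. Hence $T_0+\chi_2\Pi:L^2\to H^\gamma$ is invertible.

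\begin{prop}\label{prop:inverse}
Let $v$ be admissible. For every smooth even $e$ there are $w\in C^\infty(\Sp)$ and $\pi\in\mathcal K$ such that
\[
\mathcal R_vw+\chi_2\pi=e,\qquad \|w\|_{C^0}+|\pi|\le C\|e\|_{C^\ell}.
\]
If $\|e\|_{C^j}\le C_jN^j$ for all $j$, then $\|w\|_{C^j}\le C_j'N^{j+\ell}$ for all $j$, with constants independent of $N$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:psido} and Section \ref{sec:tame}, $\|T_v-T_0\|\le C\va_0$. So $T_v+\chi_2\Pi$ has a uniformly bounded inverse. Let $\phi=(T_v+\chi_2\Pi)^{-1}e$, $w=A_v\phi$ and $\pi=\Pi\phi$. All our constructions commute with rotations. Hence, for $R\in SO(d)$,
\[
\phi\circ R=\big(T_{v\circ R}+(\chi_2\circ R)\Pi\big)^{-1}(e\circ R).
\]
The family $v\circ R$ is admissible, so the inverse on the right is tame in $R$. Differentiating in $R$ gives
\[
\|\phi\|_{H^j}\le C_j\sum_{i\le j}N^{(j-i-k+\ell)_+}\|e\|_{H^{i+\gamma}} .
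\]
Both estimates now follow from the Sobolev embedding and the description of $A_v$ above.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{thm:prescribe}]
We solve $f_v+\chi_2\pi=E(U)+\va g$ on $\Sp$ by Moser's scheme \cite{Moser}. Let $S_N$ be standard smoothing operators that preserve even functions, with
\[
\|S_Nw\|_{C^a}\le C_{a,a'}N^{(a-a')_+}\|w\|_{C^{a'}},\qquad \|w-S_Nw\|_{C^0}\le C_aN^{-a}\|w\|_{C^a}.
\]
Put $N_{j+1}=N_j^{3/2}$ and $(v_0,\pi_0)=0$. Given $(v_j,\pi_j)$, let
\[
e_j=f_{v_j}+\chi_2\pi_j-E(U)-\va g,\qquad \va_j=\|e_j\|_{C^0}.
\]
Let $(w_j,\pi_j')$ be given by Proposition \ref{prop:inverse} with $v=v_j$ and $e=-e_j$, and set
\[
v_{j+1}=v_j+S_{N_{j+1}}w_j,\qquad \pi_{j+1}=\pi_j+\pi_j' .
\]
Let $M=10(k+2\ell+1)$. We claim that, if $N_0$ is large and $\va\max(1,\|g\|_{C^0})\le N_0^{-M}$, then for all $j$
\be\label{eq:induction}
\va_j\le N_j^{-M},\qquad \|w_j\|_{C^k}+|\pi_j'|\le N_j^{-1}.
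\ee

Suppose that the first inequality holds at $j$, and the second at all smaller indices. Then $\|v_j\|_{C^k}\le C/N_0$, and $v_j$ is admissible with $N=N_j$ and with constants independent of $j$ and $N_0$. By Lemma \ref{lem:hodo} and Proposition \ref{prop:inverse},
\[
\|e_j\|_{C^a}\le C_aN_j^a,\qquad \|w_j\|_{C^a}\le C_aN_j^{a+\ell}\qquad\mbox{for all }a .
\]
Interpolate these bounds, at a high index, with $\|e_j\|_{C^0}=\va_j$ and $\|w_j\|_{C^0}+|\pi_j'|\le C\|e_j\|_{C^\ell}$. This gives
\be\label{eq:wj}
\|w_j\|_{C^a}+|\pi_j'|\le C_a\va_j^{9/10}N_j^{a+2\ell}\qquad\mbox{for all }a,
\ee
and so the second inequality in \eqref{eq:induction} holds at $j$.

By Section \ref{sec:tame}, $\|f_{v+w}-f_v-\mathcal R_vw\|_{C^0}\le C\|w\|_{C^k}^2$. By \eqref{eq:hadamard}, $\mathcal R_v$ is bounded on $C^0$. Hence, for every $a$,
\be\label{eq:error}
\va_{j+1}\le C\|w_j\|_{C^k}^2+C\|w_j-S_{N_{j+1}}w_j\|_{C^0}\le C\va_j^{9/5}N_j^{2k+4\ell}+C_aN_j^{\ell-a/2}.
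\ee
With $a=3M+2\ell+2$, the right side is at most $CN_j^{-1}N_{j+1}^{-M}$. This closes the induction.

Finally, write $\va_j=N_j^{-M_j}$. Since $M_j\ge M$, \eqref{eq:error} gives
\[
\tfrac32M_{j+1}\ge\min\big(\tfrac85M_j,\ \tfrac a2-\ell\big)-o(1)\qquad\mbox{for each }a .
\]
Thus $M_j\to\infty$. By \eqref{eq:wj}, $v_j$ converges in every $C^a$, and $\pi_j$ converges. The limit solves the equation, and $\|v\|_{C^k}\le C/N_0$. As $\chi_2=0$ on $\cB$, the theorem is proved.
\end{proof}

\section{Spiral dynamics}\label{sec:dynamics}

\subsection{The valley}

Let $e$ be a unit vector of $\R^{d-2}$. For $\theta>10$ and $y\in\R^{d-2}$ with $|y|<2$, put
\[
\xi(\theta,y)=\big(\sqrt{1-|\eta|^2}\cos\theta,\ \sqrt{1-|\eta|^2}\sin\theta,\ \eta\big),\qquad \eta=\theta^{-1}e+\theta^{-3}y .
\]
These are coordinates on a tube in $\cB$ that spirals towards $\cC$ and is disjoint from its antipodal image. Define
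\[
g=e^{-\theta}(1+32|y|^2)\qquad\mbox{for }\theta\ge11,\ |y|\le1 .
\]
Multiply this formula by fixed cutoff functions of $\theta$ and $y$, and extend it evenly and then by zero. The derivatives of the coordinates grow only polynomially in $\theta$. So $g\ge0$ is smooth on $\Sp$, and it vanishes to infinite order on $\cC$. For $\theta\ge11$ and $|y|\le1$,
\be\label{eq:coords}
|\nabla\theta|\le C,\qquad|\nabla y|\le C\theta^3,\qquad |\nabla g|\ge c\,e^{-\theta}(1+\theta^3|y|).
\ee

In the next lemma, $\xi$ plays the role of the position of a solution, $h$ of its energy, and $\sigma$ of its speed.

\begin{lem}\label{lem:track}
For every $A\ge1$ there is $\theta_*$ with the following property. On an interval $[0,s_*)$, let $\xi$ be a locally absolutely continuous curve in $\Sp$, let $h\ge0$ be nonincreasing, and let $\sigma\ge0$ be measurable. Suppose that almost everywhere
\be\label{eq:abstract}
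|\xi'|+|\nabla g(\xi)|+|h-g(\xi)|^{1/2}\le A\sigma,\qquad h'\le-\sigma^2/A .
\ee
Suppose also that $\xi(0)$ lies in the tube, with $\theta(0)\ge\theta_*$, $|y(0)|<\frac14$ and $h(0)e^{\theta(0)}<2$. Then $\xi$ stays in the part of the tube where $|y|<1$ and $\theta>\theta(0)-3$. If $s_*=\infty$, then $h\to0$ and $\theta\to\infty$.
\end{lem}

\begin{proof}
We work on the maximal interval on which $|y|<1$ and $\theta>\theta(0)-3$. There $\sigma>0$ almost everywhere by \eqref{eq:coords}, so $h>0$. Let $w=he^\theta$.

We first show that $w\le3$. Consider times at which $2\le w\le4$. If $|y|\le\frac18$, then $h-g\ge h/4$, so $\sigma\ge c\sqrt h\ge c\theta^3h$. If $|y|>\frac18$, then $\sigma\ge c|\nabla g|\ge c\theta^3h$ as well. Hence, for large $\theta_*$,
\[
\theta'\le C\sigma\le\frac{C\sigma^2}{\theta^3h}\le-\frac{h'}h .
\]
So $w$ is nonincreasing on any interval on which $2\le w\le4$. Since $w(0)<2$ and $w$ has no upward jumps, $w\le3$ throughout.

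Let $Z$ be the set of times at which $|y|\ge\frac12$ or $w\le\frac12$. On $Z$ we have $g-h\ge e^{-\theta}/2$, so $\sigma\ge c\sqrt h$. Since $\theta\le\log(3/h)$,
\be\label{eq:length}
\int_Z(|y'|+|\theta'|)\,\ud s\le C\int_Z\frac{\theta^3\sigma^2}{\sqrt h}\,\ud s\le C\int_0^{h(0)}\frac{\log^3(3/r)}{\sqrt r}\,\ud r<\frac14
\ee
for large $\theta_*$. The times with $\theta\le\theta(0)-2$ belong to $Z$. Hence the curve reaches neither $|y|=1$ nor $\theta=\theta(0)-3$.

If $s_*=\infty$, then $\int_0^\infty\sigma^2<\infty$. By \eqref{eq:abstract} and \eqref{eq:coords}, $\theta\to\infty$ along a sequence of times. Since $h\le3e^{-\theta}$, we get $h\to0$. For any fixed $\theta_1$, all late times with $\theta\le\theta_1$ then belong to $Z$. By \eqref{eq:length}, $\theta\to\infty$.
\end{proof}

We now fix a small $\va>0$, and take $v$ from Theorem \ref{thm:prescribe} for this $g$. By \eqref{eq:mu},
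\[
\Gamma=\{u_\xi:\ \xi\in\cC\}
\]
consists of steady states. It is a simple closed $C^1$ curve, because $\xi$ is recovered from $u_\xi$ as the direction of $\int u_\xi\,x$. For a general $u\in H$, we denote the direction of $\int u\,x$ by $\xi(u)$, so that $u\in H_{\xi(u)}$. From here on, constants may depend on $\va$ and $v$.

\subsection{The fast diffusion equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In case (ii), take $d=n$, $V=0$, $W=1$, $m_0=1/p_0(n)$ and $\om=D_v$. In case (i), take \eqref{eq:VW} with $r$ from Lemma \ref{lem:hyp}, and let $\om$ be the lift of $D_v$. Let $\rho_0^{[m]}$ be $u_0\in H$, or its lift. By uniqueness of weak solutions, $\rho^{[m]}$ is, or is the lift of, an odd solution $u$ of
\[
W\pa_tu^{[p]}=-\cL u\quad\mbox{in }D_v .
\]

\textit{Step 1.} The normalized flow. Write
\[
|u|_*=\Big(\int W|u|^{p+1}\Big)^{\frac1{p+1}},\qquad I=\int(|\nabla u|^2+Vu^2),\qquad Y=I/|u|_*^2,
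\]
and let $\psi=u^{[(p+1)/2]}$. The norm $\|\cdot\|_W$ and the product $\langle\cdot,\cdot\rangle$ are those of $L^2(W\ud x)$. We use the standard energy estimates for \eqref{eq:fde}; see \cite{AK,A16}. They follow from implicit time discretization and do not require subcriticality. They state that $\psi\in H^1_{loc}([0,\infty);L^2)$, that $I$ is nonincreasing, and that for almost every $t$
\be\label{eq:energy}
\frac{2p}{p+1}\langle\psi,\psi_t\rangle=-I,\qquad \frac{\ud I}{\ud t}\le-\frac{8p}{(p+1)^2}\|\psi_t\|_W^2 .
\ee
Since $|u|_*^{p+1}=\|\psi\|_W^2$, they imply
\be\label{eq:Y}
\frac{\ud}{\ud t}|u|_*^{p-1}=-(1-m)Y,\qquad \frac{\ud}{\ud t}\log Y\le-\frac{8p}{(p+1)^2I}\Big(\|\psi_t\|_W^2-\frac{\langle\psi,\psi_t\rangle^2}{\|\psi\|_W^2}\Big).
\ee
So $Y$ is nonincreasing, and $|u|_*^{p-1}$ is comparable to $T^*-t$.

As in \cite{JX24}, put $\bar u=u/|u|_*$ and $\ud s=|u|_*^{1-p}\ud t$, so that $s\in[0,\infty)$. With $\sigma=\|\pa_s\bar u^{[(p+1)/2]}\|_W$, we have
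\[
W\pa_s\bar u^{[p]}=-\cL\bar u+YW\bar u^{[p]},\qquad \frac{\ud Y}{\ud s}\le-\frac{8p}{(p+1)^2}\sigma^2,\qquad \|\pa_s\bar u^{[p]}\|_{L^{\frac{p+1}p}}\le C\sigma,
\]
where the last bound is H\"older's inequality. The function $\hat u=Y^{1/(p-1)}\bar u$ satisfies $E'(\hat u)\hat u=0$ and $E(\hat u)=\frac{p-1}{2(p+1)}Y^{\frac{p+1}{p-1}}$. Thus $h=(E(\hat u)-E(U))/\va$ is nonincreasing, and
\be\label{eq:hs}
h'\le-c\sigma^2,\qquad\|E'(\hat u)\|_{H^{-1}}\le C\sigma .
\ee

\textit{Step 2.} The position. The speed of $\xi(u)$ need not be controlled by $\sigma$, so we use a different moment. Let $\mathfrak m(u)$ be the direction of $\int Wu^{[p]}x$. The map $\Lambda(\xi)=\mathfrak m(u_\xi)$ is $C^1$ close to the identity, since $\va$ is small. So it is a diffeomorphism of $\Sp$. Put $\xi=\xi(u)$ and $\hat\xi=\Lambda^{-1}(\mathfrak m(u))$. As long as $\hat u$ is near $u_\xi$,
\be\label{eq:hatxi}
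|\hat\xi'|\le C\sigma,\qquad |\hat\xi-\xi|\le C\|\hat u-u_\xi\| .
\ee

\textit{Step 3.} Let $\xi_1=\xi(\theta_1,0)$ with $\theta_1$ large. For $u_0=u_{\xi_1}$ we have $\hat u(0)=u_{\xi_1}$, $\hat\xi(0)=\xi_1$ and $h(0)=e^{-\theta_1}$. So the initial conditions of Lemma \ref{lem:track} hold for $\hat\xi$ and $h$ whenever $u_0$ lies in a small neighborhood of $u_{\xi_1}$ in $H$. This neighborhood contains functions in $C_c^\infty$.

Fix a small $\delta_1>0$, independent of $\theta_1$. Let $[0,s_*)$ be the maximal interval on which
\[
\xi\in\cB,\qquad\hat\xi\in\cB,\qquad|\bar u-\bar u_\xi|_*<\delta_1,
\]
where $\bar u_\xi=u_\xi/|u_\xi|_*$. These quantities are continuous in $s$. Since $g\ge0$, on this interval $Y(u)\le Y(u_\xi)+Ce^{-\theta_1}$. Expanding the quadratic form,
\[
c\|\bar u-\bar u_\xi\|^2\le Y(u)-Y(u_\xi)-2\int(\bar u-\bar u_\xi)\cL\bar u_\xi\le Ce^{-\theta_1}+C\delta_1 .
\]
Hence Lemma \ref{lem:local} applies to $\hat u$. Its second part gives
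\be\label{eq:close}
h\ge g(\xi)+c\|\hat u-u_\xi\|^2\ge0 .
\ee
Its first part and \eqref{eq:hs} give $\|\hat u-u_\xi\|+|\nabla g(\xi)|+|h-g(\xi)|^{1/2}\le C\sigma$. By \eqref{eq:hatxi}, $|\hat\xi-\xi|\le C\sigma$. As $g$ is $C^2$, the same bound therefore holds for $|\nabla g(\hat\xi)|+|h-g(\hat\xi)|^{1/2}$.

Thus $(\hat\xi,h,\sigma)$ satisfies \eqref{eq:abstract}, with $A$ independent of $\theta_1$. For large $\theta_1$, Lemma \ref{lem:track} keeps $\hat\xi$ close to $\cC$. By \eqref{eq:close} and \eqref{eq:hatxi}, $\|\hat u-u_\xi\|+|\hat\xi-\xi|\le Ce^{-\theta_1/2}$. Hence $s_*=\infty$.

Lemma \ref{lem:track} now gives $h\to0$ and $\theta\to\infty$. So $\hat u-u_{\hat\xi}\to0$ in $H$, while $\hat\xi$ approaches $\cC$ and runs around it infinitely many times. By \eqref{eq:Y}, $|u|_*^{p-1}=(1+o(1))(1-m)(T^*-t)Y$. Therefore $\widetilde u$ equals $(1+o(1))\hat u$, or its lift, and the theorem holds with the curve $\Gamma$, or its lift. In case (ii), $D_v$ is convex because $\|v\|_{C^2}$ is small.
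\end{proof}

\subsection{The semilinear heat equation}

\begin{proof}[Proof of Theorem \ref{thm:heat}]
Take $\om=D_v$ as in case (ii). Let $\xi_1=\xi(\theta_1,0)$ with $\theta_1$ large, and $h_1=e^{-\theta_1}$. Put $h(u)=(E(u)-E(U))/\va$. The function $\lambda\mapsto h(\lambda u_{\xi_1})$ has a nondegenerate maximum $h_1$ at $\lambda=1$. Let $\lambda_-<1<\lambda_+$ be the positive points at which it equals $-h_1$. For $\lambda\in[\lambda_-,\lambda_+]$, let $u$ be the solution with initial value $\lambda u_{\xi_1}$. It is odd. Write
\[
\sigma=\|u_t\|_2,\qquad \xi=\xi(u),\qquad r=\|u-u_\xi\|_2,
\]
so that $h'=-\sigma^2/\va$ and $\|E'(u)\|_{H^{-1}}\le C\sigma$.

We follow $u$ as long as $h\ge-h_1$, $\xi\in\cB$ and $r<\delta_1$, where $\delta_1$ is small and independent of $\theta_1$. Since $p<1+\frac4n$ and $h\le h_1$, the Gagliardo-Nirenberg inequality bounds $u$ in $H$. So the solution does not blow up, and $u-u_\xi$ is small in $L^{p+1}$. As $E(u)\le E(u_\xi)+\va h_1$, it is also small in $H$. By Lemma \ref{lem:local}, \eqref{eq:abstract} holds and $r\le C\sigma$.

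Since $|r'|\le C\sigma$, we have $|(r^2)'|\le-Ch'$, and hence $r^2\le Ch_1$. While $h\ge0$, Lemma \ref{lem:track} keeps $\xi$ close to $\cC$. When $h<0$, we have $\sigma^2\ge c|h|$ because $g\ge0$, so $\xi$ travels a distance of at most $C\sqrt{h_1}$. Hence we can follow $u$ until the time $t(\lambda)\in[0,\infty]$ at which $h=-h_1$.

Suppose that $t(\lambda)$ is finite for all $\lambda$. It is continuous, since $h'<0$ at that time. By the second part of Lemma \ref{lem:local}, $E'(u)u\ne0$ at time $t(\lambda)$. But this quantity has opposite signs for $\lambda=\lambda_\pm$, a contradiction.

So $t(\lambda)=\infty$ for some $\lambda$. For this solution $h\ge0$ at all times, since otherwise $h'\le-c|h|$ would drive $h$ to $-h_1$. Lemma \ref{lem:track} gives $\theta\to\infty$. The solution is bounded in $H$ and $p$ is subcritical, so it is bounded in $L^\infty$ and its orbit is precompact in $H$. Every limit point $S$ is a steady state, and so $S=u_{\xi(S)}$ by Lemma \ref{lem:local}. The limit points of $\xi$ fill $\cC$. Hence the $\omega$-limit set is $\Gamma$.
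\end{proof}

\end{document}
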